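\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bF}{\overline{F}}
\newcommand{\eps}{\varepsilon}

\title{Long-range last-passage percolation in higher dimensions: optimal packings of boxes and simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give i.i.d.\ weights to all lattice boxes, or to all lattice simplices, in $[0,n]^d$, and look for the heaviest family of disjoint ones. For $d=1$ this is the long-range last-passage model of Foss, Martin and Schmidt. Our main estimate says that a region $\Omega$ has at most $(C|\Omega|/k)^{sk}$ packings by $k$ tiles, where $s=2$ for boxes and $s=d+1$ for simplices. It follows that the largest disjoint subfamily of $n$ random boxes has size asymptotic to a constant times $\sqrt n$ in every dimension, which settles a problem of Coffman, Lueker, Spencer and Winkler. It also follows that the number of lattice triangulations of a polytope of any fixed dimension is at most exponential in its volume. In the weighted model we find the necessary and sufficient condition for a law of large numbers, for boxes in every dimension and for simplices in dimensions two and three. For boxes it is strictly stronger than finite variance. We also obtain the order of growth for boxes at the critical tail, and scaling limits for heavier tails.

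\medskip\noindent
{\scshape Mathematics Subject Classification: 60K35, 60D05, 52B20, 05C69}
\end{abstract}

\section{Introduction}

We consider a random optimisation problem in the cube $Q_n=[0,n]^d$. It comes in two versions. In the first, a \emph{tile} is an open axis-parallel box with vertices in $\ZZ^d$, and we put $s=2$. In the second, a tile is the interior of a $d$-dimensional simplex with vertices in $\ZZ^d$, and we put $s=d+1$. Thus $s$ is the number of points needed to specify a tile. A \emph{packing} of a set $\Omega$ is a family of pairwise disjoint tiles contained in $\Omega$. Each tile $T$ carries a weight $v_T\ge0$. The weights are independent copies of a random variable $v$ with tail $\bF(x)=\PP(v>x)$, and the quantity of interest is
\[
w_n=\max\Big\{\sum_{T\in\pi}v_T:\ \pi\text{ is a packing of }Q_n\Big\}.
\]

When $d=1$ the two versions coincide. A tile is an interval $(i,j)$, and a maximal packing is an increasing path from $0$ to $n$. So $w_n$ is the passage time of the long-range last-passage model of Foss, Martin and Schmidt \cite{FMS} with all edges present; see \cite{FKMR} for a survey of related models and \cite{CD} for a first-passage counterpart. It is shown in \cite{FMS} that $w_n$ grows linearly precisely when $\EE v^2<\infty$, and that $w_n$ has a continuum scaling limit when the tail is regularly varying with index in $(0,2)$. Behind the exponent $2$ lies the fact that about $2\sqrt{n/\pi}$ disjoint intervals can be chosen from $n$ random ones \cite{JSW}. The proofs in \cite{FMS} use renewal points and a comparison with increasing subsequences, and both depend on the order of the line.

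From now on $d\ge2$. The new difficulty is that tiles of a given volume have many different shapes. It appears already for $n$ random boxes without weights. Coffman, Lueker, Spencer and Winkler \cite{CLSW} proved that the largest disjoint subfamily has expected size of order $\sqrt n$ when $d=2$. For $d\ge3$ they placed it between constant multiples of $\sqrt n$ and $\sqrt n(\log n)^{(d-1)/2}$, and left the true order as an open problem. The best upper bound that we know of is $O(\sqrt n(\log n)^{d/2-1}\log\log n)$, which follows from Tran's estimate \cite{Tran} of the number of points needed to pierce all the boxes. We show that the order is $\sqrt n$ in every dimension. For random simplices it is $n^{1/(d+1)}$.

Both results come from a deterministic bound on the number of packings. Its simplest case is an exponential bound on the number of lattice triangulations. In the plane this is classical \cite{ACNS,Anclin}. For regular triangulations in any dimension it holds because such a triangulation is determined by its vector of vertex volumes \cite[Chapter 7]{GKZ}. An exponential bound for a different count, that of the combinatorial types of geometric triangulations, is proved in \cite{AB}. We are not aware of an earlier exponential bound for all lattice triangulations when $d\ge3$.

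For the weighted model we find that the second moment criterion is special to the line. In higher dimensions it is replaced by an integral test. Something similar happens in nearest-neighbour last-passage percolation. There Martin \cite{Martin} gave a sufficient condition for linear growth, Ganguly, Ginsburg and Nam \cite{GGN} showed that a second moment does not suffice in the plane, and Baslingker, Spivak and Vir\'ag \cite{BSV1,BSV2} found the exact condition. Those results concern paths and lattice animals, and we do not use them.

The idea of the proof is as follows. If many tiles of similar volume contain one point, then most pairs of them have very different shapes, so their intersections are small. Hence a family that covers $\Omega$ many times must contain a very large number of intersecting pairs. The method of Kleitman and Winston \cite{KW} converts this into a bound on the number of packings. The general plan of counting non-crossing families by means of a crossing inequality goes back to \cite{ACNS}; see also \cite{DS}. For boxes the space of shapes is flat and the geometric step is elementary. For simplices it is $SL_d(\RR)$, and we use the Kunze--Stein inequality.

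Section 2 states the results. Section 3 contains the proofs that do not involve weights. The laws of large numbers are proved in Section 4, and the results for heavier tails in Section 5.

\section{Main results}

We write $|\Omega|$ for volume. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$, and on the exponents $\gamma$ and $\theta$ where these occur. They may change from line to line. A statement applies to both kinds of tile unless one kind is named.

\subsection{Packings without weights}

For a bounded measurable set $\Omega\subset\RR^d$ and $\lambda\ge0$, let
\[
Z_\Omega(\lambda)=\sum_\pi\lambda^{\#\pi},
\]
where the sum runs over all packings of $\Omega$, including the empty one.

\begin{theorem}\label{count}
For all $\Omega$ and $\lambda$,
\[
\log Z_\Omega(\lambda)\le C|\Omega|\lambda^{1/s}.
\]
In particular, $\Omega$ has at most $(C|\Omega|/k)^{sk}$ packings with $k$ tiles.
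\end{theorem}

Up to a factor $C^k$, the last expression is the number of ways to choose $sk$ points from a set of size $|\Omega|$. Taking $\lambda=1$ gives the following.

\begin{corollary}\label{tri}
A $d$-dimensional polytope $P$ has at most $e^{C|P|}$ triangulations with vertices in $\ZZ^d$.
\end{corollary}

This is sharp apart from the constant. To see it, let $d+1$ divide $n$, triangulate $Q_n$ using all points of $(d+1)\ZZ^d\cap Q_n$, and subdivide any subset of the simplices at their barycentres.

A \emph{random tile} is generated by $s$ independent uniform points of $[0,1]^d$. In the case of boxes the two points are opposite corners, which is the model of \cite{CLSW}. In the case of simplices the points are the vertices. Let $Y_1,Y_2,\dots$ be independent random tiles, and let $\Lambda_n$ be the largest number of pairwise disjoint tiles among $Y_1,\dots,Y_n$.

\begin{theorem}\label{random}
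There is a constant $\kappa\in(0,\infty)$, depending on $d$ and on the kind of tile, such that
\[
\frac{\Lambda_n}{n^{1/s}}\to\kappa\quad\text{a.s.\ and in }L^2.
\]
Moreover $\PP(\Lambda_n\ge k)\le(Cn/k^s)^k$ for all $n,k\ge1$.
\end{theorem}

\begin{remark}
With high probability, at least $c\sqrt n(\log n)^{d/2-1}$ points are needed to pierce $n$ random boxes \cite{Tran}. So for $d\ge3$ the ratio of the piercing number to the packing number tends to infinity for random boxes. That this ratio can be unbounded was shown by Tomon \cite{Tomon}.
\end{remark}

\subsection{Weights with a law of large numbers}

Define $\mu=\sup_n n^{-d}\EE w_n\in[0,\infty]$. Superadditivity gives $w_n/n^d\to\mu$ a.s., and also in $L^1$ if $\mu<\infty$; see Section \ref{conv}. The problem is to decide when $\mu$ is finite. Put
\[
\Psi(\rho)=\rho\,\log^{d-1}(e+1/\rho),\qquad\Psi(0)=0.
\]

\begin{theorem}\label{boxes}
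For boxes, $\mu<\infty$ if and only if
\begin{equation}\label{test}
\int_1^\infty\Psi\big(x^2\bF(x)\big)\,\frac{dx}{x}<\infty.
\end{equation}
\end{theorem}

Setting $d=1$ in \eqref{test} recovers the condition $\EE v^2<\infty$ of \cite{FMS}.

\begin{example}
Suppose that $\bF(x)=x^{-2}(\log x)^{-1}(\log\log x)^{-\beta}$ for large $x$. The variance is finite when $\beta>1$, but \eqref{test} holds only when $\beta>d$.
\end{example}

For simplices the relevant integrals are
\[
J_\theta=\int_1^\infty\big(x^{d+1}\bF(x)\big)^\theta\,\frac{dx}{x}.
\]

\begin{theorem}\label{simplices}
For simplices in dimension $2$ or $3$, $\mu<\infty$ if and only if $J_{1/d}<\infty$. In every dimension $J_{1/d}<\infty$ is necessary, and it is sufficient that $J_\theta<\infty$ for some $\theta\in(\frac1{d+1},\frac1d)$.
\end{theorem}

\begin{remark}
For $d\ge4$ we have not been able to show that $J_{1/d}<\infty$ is sufficient. The theorem does show, in every dimension, that the tail $x^{-d-1}(\log x)^{-\beta}$ gives $\mu<\infty$ exactly when $\beta>d$. We make no claim about a central limit theorem for either model.
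\end{remark}

\subsection{Weights with heavier tails}

The tail of index $2$ is singled out in \cite{FMS} as the critical case on the line. For boxes it remains critical, and we have the following.

\begin{theorem}\label{critical}
Consider boxes, and suppose that $\bF(x)\asymp x^{-2}$ as $x\to\infty$. Then, with constants depending on $d$ and $\bF$,
\[
\EE w_n\asymp n^d(\log n)^{1/2}(\log\log n)^{(d-1)/2},\qquad \EE|w_n-\EE w_n|=O(n^d).
\]
\end{theorem}

Now suppose that $\bF$ is regularly varying with index $\alpha\in(0,s)$, meaning that $\bF(tx)/\bF(x)\to t^{-\alpha}$ as $x\to\infty$ for every $t>0$. Let $K_n\asymp n^{ds}$ be the number of tiles in $Q_n$, and let $b_n=\inf\{x:\bF(x)\le1/K_n\}$. Take independent standard exponential variables $E_1,E_2,\dots$, independent of the random tiles $Y_i$. Put $M_i=(E_1+\dots+E_i)^{-1/\alpha}$ and
\[
w=\sup\Big\{\sum_{i\in A}M_i:\ \text{the tiles }Y_i,\ i\in A,\text{ are pairwise disjoint}\Big\}.
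\]

\begin{theorem}\label{heavy}
If $\bF$ is regularly varying with index $\alpha\in(0,s)$, then $w<\infty$ a.s.\ and $w_n/b_n\to w$ in distribution.
\end{theorem}

\section{Proofs for the model without weights}

We first bound the partition function of a general family of sets in terms of its overlaps at a single point. We then estimate these overlaps for boxes and for simplices.

\subsection{From overlaps to partition functions}

The first lemma is a version of the argument of Kleitman and Winston \cite{KW}. For a set $A$ of vertices of a graph, let $Z_A(\lambda)$ be the sum of $\lambda^{\#I}$ over the independent sets $I\subseteq A$.

\begin{lemma}\label{kw}
Let $\lambda>0$ and let $D:(0,\infty)\to(0,\infty)$ be nondecreasing. Suppose that every nonempty vertex set $A$ of a finite graph contains a vertex whose closed neighbourhood has at least $D(\#A)$ elements in $A$. Then for every $A$,
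\[
\log Z_A(\lambda)\le\int_0^\infty\frac{\log(1+\lambda D(t))}{D(t)}\,dt.
\]
\end{lemma}

\begin{proof}
The function $\varphi(y)=y^{-1}\log(1+\lambda y)$ is decreasing. Put $D_i=\max(1,D(i))$ and $S_i=\sum_{j=1}^i\varphi(D_j)$. Each $S_i$ is at most the integral in the statement, so it is enough to prove that $Z_A\le e^{S_{\#A}}$.

We use induction on $i=\#A$, the case $i=0$ being trivial. Choose a vertex $u\in A$ whose closed neighbourhood $N$ in $A$ has at least $D_i$ elements. Write $z=e^{-\varphi(D_i)}$. Since $\varphi(D_j)\ge\varphi(D_i)$ for $j\le i$,
\[
Z_A=Z_{A\setminus\{u\}}+\lambda Z_{A\setminus N}\le e^{S_i}\big(z+\lambda z^{D_i}\big).
\]
Now $z^{D_i}=(1+\lambda D_i)^{-1}$. Hence $\lambda z^{D_i}=(1-z^{D_i})/D_i\le1-z$, by Bernoulli's inequality.
\end{proof}

Let $V,B>0$, and let $h:(0,\infty)\to(0,\infty)$ be nondecreasing. Consider a finite family of open subsets of $\Omega$ with volumes in $[V,2V)$. We say that it has the \emph{overlap property} with $B$ and $h$ if every subfamily $\cA$ of $m\ge1$ sets with a common point satisfies
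\begin{equation}\label{overlap}
\frac1{m^2}\sum_{T,T'\in\cA}\frac{V}{|T\cap T'|}\ge h(m/B).
\end{equation}

\begin{proposition}\label{general}
Suppose that the overlap property holds, and put $H(t)=th(t)/2$. Then the sum $Z(\lambda)$ of $\lambda^{\#\pi}$ over pairwise disjoint subfamilies $\pi$ satisfies
\[
\log Z(\lambda)\le\frac{2|\Omega|}{V}\int_0^\infty\frac{\log(1+\lambda BH(t))}{H(t)}\,dt.
\]
\end{proposition}

\begin{proof}
Take any $i\ge1$ sets from the family, and let $m(x)$ be the number of them that contain $x$. Put $\bar m=iV/(2|\Omega|)$. Since $\int m\ge iV$, we have $\int_{\{m\ge\bar m\}}m\ge iV/2$. The number of ordered intersecting pairs among the chosen sets, including pairs $(T,T)$, equals
\[
\int_\Omega\ \sum_{T,T'\ni x}\frac{1}{|T\cap T'|}\,dx
\ge\frac1V\int_{\{m\ge\bar m\}}m(x)^2\,h\big(m(x)/B\big)\,dx
\ge\frac i2\,\bar m\,h(\bar m/B).
\]
So one of the sets meets at least $BH(\bar m/B)$ of them. Apply Lemma \ref{kw} to the intersection graph with $D(i)=BH\big(iV/(2|\Omega|B)\big)$, and change variables in the integral.
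\end{proof}

From now on $V$ runs through the integer powers of $2$. A tile has \emph{class} $V$ if its volume lies in $[V,2V)$. All tiles have volume at least $1/d!$, so only classes with $V\ge c$ occur.

\subsection{Overlaps of boxes}

\begin{lemma}\label{boxoverlap}
The boxes of class $V$ have the overlap property with $B=V^2$ and $h(t)=c\exp(c\,t^{1/(d-1)})$.
\end{lemma}

\begin{proof}
Let $\cA$ consist of $m$ boxes of class $V$ containing $x$. For boxes $T,T'$ with side lengths $\ell_i,\ell_i'$, put $r(T,T')=\sum_i|\log(\ell_i/\ell_i')|$. Then
\[
|T\cap T'|\le\prod_i\min(\ell_i,\ell_i')=\sqrt{|T||T'|}\,e^{-r(T,T')/2}\le2Ve^{-r(T,T')/2}.
\]

Fix $T$ and $r\ge0$. We count the $T'\in\cA$ with $r(T,T')\le r$. Given $\ell_1',\dots,\ell_{d-1}'$, there are at most $2V/(\ell_1'\cdots\ell_{d-1}')$ choices of $\ell_d'$. The sum of $1/\ell$ over the integers in $[e^{-r}\ell_i,e^r\ell_i]$ is at most $1+2r$. Given all the side lengths, at most $2V$ boxes contain $x$. So the count is at most $4V^2(1+2r)^{d-1}$.

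Define $r>-1/2$ by $4V^2(1+2r)^{d-1}=m/2$. For each $T$, at least half of the $T'$ have $r(T,T')>r$; this is trivial if $r<0$. Hence the left side of \eqref{overlap} is at least $e^{r/2}/4$.
\end{proof}

\subsection{Overlaps of simplices}

Let $G=SL_d(\RR)$, with a fixed Haar measure, which is both left and right invariant. For $g\in G$ write $e^{a_1}\ge\dots\ge e^{a_d}$ for the singular values, so that $\sum a_i=0$. Put
\[
\delta(g)=\prod_i\max(1,e^{a_i})=\exp\Big(\frac12\sum_i|a_i|\Big).
\]
We use two standard facts. First, the image of Haar measure under $g\mapsto(a_1,\dots,a_d)$ has density proportional to
\begin{equation}\label{haar}
\prod_{i<j}\sinh(a_i-a_j)\le\exp\Big(\sum_i(d+1-2i)a_i\Big)
\end{equation}
with respect to Lebesgue measure on $\{a_1\ge\dots\ge a_d,\ \sum a_i=0\}$; see \cite[Chapter I, Theorem 5.8]{Helgason}. Second, the Kunze--Stein inequality \cite{Cowling} states that for each $p\in[1,2)$,
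\begin{equation}\label{ks}
\|f*\varphi\|_{L^2(G)}\le C_p\|f\|_{L^2(G)}\|\varphi\|_{L^p(G)}.
\end{equation}

\begin{lemma}\label{simplexoverlap}
Let $0<\gamma<1/(d-1)$. The simplices of class $V$ have the overlap property with $B=V^{d+1}$ and $h(t)=ct^\gamma$. If $d\le3$, this also holds for $\gamma=1/(d-1)$.
\end{lemma}

\begin{proof}
Let $\cA$ consist of $m$ simplices of class $V$ containing $x$, and put $t=m/V^{d+1}$. Order the vertices $p_0,\dots,p_d$ of each $T\in\cA$ so that the integer matrix $X_T$ with columns $p_i-p_0$ has positive determinant. This determinant is $d!\,|T|$. Let $g_T=(\det X_T)^{-1/d}X_T\in G$. Note that
\begin{equation}\label{inside}
\overline T\subset x+X_T[-1,1]^d.
\end{equation}
Fix a compact neighbourhood $U$ of the identity in $G$. Choose $T$ uniformly from $\cA$, choose $u$ independently from normalised Haar measure on $U$, and put $g=g_Tu$. Let $(T',g')$ be an independent copy of $(T,g)$.

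\medskip\noindent
\emph{The density $f$ of $g$ is at most $C/t$.}
It suffices to show that a point of $G$ lies in at most $CV^{d+1}$ of the sets $g_TU$. If $g_TU$ meets $g_{T_0}U$, then $X_{T_0}^{-1}X_T$ has bounded entries. By \eqref{inside}, the vertices of $T$ then lie in $x+X_{T_0}[-C,C]^d$. This set is covered by a bounded number of translates of $X_{T_0}[0,1)^d$, and each translate contains exactly $\det X_{T_0}$ lattice points. So there are at most $CV$ choices for each vertex of $T$.

\medskip\noindent
\emph{Reduction to an estimate on $G$.}
Let $\mathbb B$ be the Euclidean unit ball. By \eqref{inside} we have $T-x\subset CV^{1/d}g\mathbb B$, and likewise for $T'$. Therefore
\[
|T\cap T'|\le CV\,|\mathbb B\cap g^{-1}g'\mathbb B|\le CV/\delta(g^{-1}g').
\]
It remains to prove that $\EE\,\delta(g^{-1}g')\ge ct^\gamma$.

\medskip\noindent
\emph{The case $\gamma<1/(d-1)$.}
Let $E_R=\{\delta\le R\}$, which is empty for $R<1$. The right side of \eqref{haar} is at most $\delta^{2(d-1)}$. So for $R\ge1$ the Haar measure of $E_R$ is at most $CR^{2(d-1)}(1+\log R)^{d-1}$. Choose $p<2$ with $2(d-1)/p<1/\gamma$. By \eqref{ks} and $\|f\|_2^2\le\|f\|_\infty$,
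\[
\PP(g^{-1}g'\in E_R)=\langle f*\mathbf 1_{E_R},f\rangle\le C\|f\|_2^2\,\|\mathbf 1_{E_R}\|_p\le CR^{1/\gamma}/t.
\]
This is at most $1/2$ when $R=ct^\gamma$, as required.

\medskip\noindent
\emph{The case $d\le3$ and $\gamma=1/(d-1)$.}
Write $\|\cdot\|$ for the operator norm and put $\Delta=\EE\|g^{-1}g'\|\le\EE\,\delta(g^{-1}g')$. The function $y\mapsto\EE|g^{-1}y|$ is a norm on $\RR^d$. By John's theorem there is a matrix $z$ with positive determinant such that
\[
|zy|\le\EE|g^{-1}y|\le\sqrt d\,|zy|\qquad\text{for all }y.
\]
The first inequality gives $\|zg'\|\le\EE(\|g^{-1}g'\|\mid g')$, so $\EE\|zg\|\le\Delta$. The second, applied to the columns of $z^{-1}$, gives $\EE\|(zg)^{-1}\|\le d^{3/2}$. Hence, with probability at least $1/2$, all singular values of $zg$ lie in $[(4d^{3/2})^{-1},4\Delta]$.

Let $z_0\in G$ be the positive multiple of $z$ with determinant one. On this event the numbers $a_i$ belonging to $z_0g$ lie in a fixed interval $[A,A']$ with $e^{A'-A}=C\Delta$. For $d\le3$ the right side of \eqref{haar} equals $e^{(d-1)(a_1-a_d)}$. We integrate it in the coordinate $a_1-a_2\le A'-A$ if $d=2$, and in the coordinates $a_1\le A'$, $a_3\ge A$ if $d=3$. In both cases $z_0g$ lies in a set of Haar measure at most $C\Delta^{d-1}$. Since $z_0g$ has density at most $C/t$, we obtain $1/2\le C\Delta^{d-1}/t$.
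\end{proof}

\subsection{Proof of Theorem \ref{count}}

Let $Z_{\Omega,V}(\lambda)$ be the partition function of packings that use only tiles of class $V$.

\begin{proposition}\label{oneclass}
For all $\Omega$, $V$ and $\lambda$,
\[
\log Z_{\Omega,V}(\lambda)\le C\,\frac{|\Omega|}{V}\,\Phi(\lambda V^s).
\]
For boxes we may take $\Phi=\Psi$, or $\Phi(\rho)=\rho^\theta$ with $0<\theta<1$. For simplices we may take $\Phi(\rho)=\rho^\theta$ with $0<\theta<1/d$, and also with $\theta=1/d$ if $d\le3$.
\end{proposition}

\begin{proof}
We may assume that $\rho=\lambda V^s>0$. Apply Proposition \ref{general} with $B=V^s$. If $h(t)=ct^\gamma$, the substitution $u=\rho^{1/(1+\gamma)}t$ gives
\[
\int_0^\infty\frac{\log(1+c\rho t^{1+\gamma})}{ct^{1+\gamma}}\,dt=C\rho^{\gamma/(1+\gamma)}.
\]
Lemma \ref{boxoverlap} allows every $\gamma>0$ for boxes, and Lemma \ref{simplexoverlap} gives the permitted values for simplices. This proves all the power bounds.

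For $\Phi=\Psi$ we use the function $h$ of Lemma \ref{boxoverlap} itself. Put $t_0=C_0\log^{d-1}(e+1/\rho)$, with $C_0$ so large that $\int_{t_0}^\infty H^{-1/2}\le C\sqrt\rho$ for all $\rho$. Since $\log(1+y)\le\min(y,\sqrt y)$,
\[
\int_0^\infty\frac{\log(1+\rho H)}{H}\le\rho t_0+\sqrt\rho\int_{t_0}^\infty H^{-1/2}\le C\Psi(\rho).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
A packing is the union of its classes, so $Z_\Omega\le\prod_VZ_{\Omega,V}$. For both kinds of tile, Proposition \ref{oneclass} permits exponents $\theta_1<1/s<\theta_2$. With $y=V\lambda^{1/s}>0$,
\[
\log Z_\Omega(\lambda)\le C|\Omega|\lambda^{1/s}\sum_V\min\big(y^{s\theta_1-1},y^{s\theta_2-1}\big)\le C|\Omega|\lambda^{1/s}.
\]
The number of packings with $k$ tiles is at most $\lambda^{-k}Z_\Omega(\lambda)$. Take $\lambda=(k/|\Omega|)^s$.
\end{proof}

\subsection{Proof of Theorem \ref{random}}

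Almost surely the $Y_i$ are nondegenerate, and any two of them either intersect or have disjoint closures. Let $p_k$ be the probability that $Y_1,\dots,Y_k$ are pairwise disjoint.

Replace each generating point $z$ by $\lfloor Nz\rfloor$, which is uniform on $\{0,\dots,N-1\}^d$. If $Y_1,\dots,Y_k$ are disjoint, then for all large $N$ the new points generate a packing of $Q_N$ with $k$ tiles. A lattice tile is generated by a bounded number of $s$-tuples. So Fatou's lemma and Theorem \ref{count} give
\[
p_k\le\liminf_{N\to\infty}\frac{k!\,C^k\,(CN^d/k)^{sk}}{N^{dsk}}\le k!\,(C/k^s)^k.
\]
Thus $\PP(\Lambda_n\ge k)\le\binom nk p_k\le(Cn/k^s)^k$. In particular $\EE\Lambda_n\le Cn^{1/s}$.

Let $P_t$ be an independent Poisson variable with mean $t$, and put $\psi(t)=\EE\Lambda_{P_t}$. The function $\psi$ is increasing, and by Jensen's inequality
\begin{equation}\label{psi}
\psi(t)\le Ct^{1/s}.
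\end{equation}
Cut $[0,1]^d$ into $m^d$ equal cubes. A random tile lies in a given one with probability $m^{-ds}$, and conditionally on this it is a scaled random tile. Hence $\psi(m^{ds}t)\ge m^d\psi(t)$. Together with monotonicity, this shows that
\[
t^{-1/s}\psi(t)\to\kappa:=\sup_{u>0}u^{-1/s}\psi(u)\in(0,\infty).
\]
Since $0\le\Lambda_{n+1}-\Lambda_n\le1$, comparison with $P_{(1\pm\eps)n}$ gives $n^{-1/s}\EE\Lambda_n\to\kappa$.

Finally we use the Efron--Stein inequality in the following form \cite[Theorem 3.1]{BLM}. If $X$ is a square-integrable function of independent variables, and $X^{(i)}$ is obtained by resampling the $i$th variable, then
\begin{equation}\label{es}
\operatorname{Var}X\le\sum_i\EE(X-X^{(i)})_+^2.
\end{equation}
Fix an optimal subfamily. Resampling $Y_i$ lowers $\Lambda_n$ by at most one, and only if $Y_i$ belongs to that subfamily. So $\operatorname{Var}\Lambda_n\le\EE\Lambda_n$, which gives convergence in $L^2$. Chebyshev's inequality gives almost sure convergence along $n=\lfloor(1+\eps)^j\rfloor$ for each $\eps>0$, and monotonicity in $n$ completes the proof.\qed

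\section{Proofs of the laws of large numbers}

\subsection{Convergence and the upper bound}\label{conv}

The maximal weight of a packing of a lattice box is stationary, and it is superadditive when the box is cut into smaller ones. Cutting $Q_n$ into cubes of side $m$ gives $\liminf w_n/n^d\ge m^{-d}\EE w_m$ a.s., and the same bound for expectations. So $n^{-d}\EE w_n\to\mu$ and $\liminf w_n/n^d\ge\mu$ a.s. If $\mu<\infty$, the multiparameter superadditive ergodic theorem \cite{AK} says that $w_n/n^d$ converges a.s. The limit equals $\mu$ by Fatou's lemma, and convergence in $L^1$ follows from Scheff\'e's lemma.

As in \cite{Martin}, we estimate the weight level by level. Let $N(x)$ be the largest size of a packing of $Q_n$ in which all weights exceed $x$. Let $N_V(x)$ be the same quantity for tiles of class $V$. Bounding a maximum by a sum gives $\EE e^{N(x)}\le Z_{Q_n}(e\bF(x))$, and similarly for $N_V$. So by Jensen's inequality, Theorem \ref{count} and Proposition \ref{oneclass},
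\begin{equation}\label{levels}
\EE N(x)\le Cn^d\,\bF(x)^{1/s},\qquad \EE N_V(x)\le C\,\frac{n^d}{V}\,\Phi\big(V^s\bF(x)\big).
\end{equation}

For the rest of the paper, $\Phi=\Psi$ in the case of boxes. In the case of simplices, $\Phi(\rho)=\rho^\theta$ with an exponent $\theta>1/s$ permitted by Proposition \ref{oneclass}. Taking $\theta=3/4$ for boxes, we have in both cases $s\theta>1$ and
\begin{equation}\label{Phi}
\frac{\rho'}{\rho}\,\Phi(\rho)\le\Phi(\rho')\le C\Big(\frac{\rho'}{\rho}\Big)^\theta\Phi(\rho)\qquad\text{for }0<\rho'\le\rho.
\end{equation}

\begin{proposition}\label{upper}
For all $a>0$ and $n\ge1$,
\[
\EE w_n\le an^d\bigg(1+C\int_{ca}^\infty\Phi\big(a^{-s}x^s\bF(x)\big)\,\frac{dx}{x}\bigg).
\]
\end{proposition}

\begin{proof}
A tile of class $V$ has $v_T\le a|T|+(v_T-aV)_+$. The volumes in a packing add up to at most $n^d$, so
\[
w_n\le an^d+\sum_{V\ge c}\int_{aV}^\infty N_V(x)\,dx.
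\]
Take expectations, use \eqref{levels}, and exchange the sum and the integral. By \eqref{Phi},
\[
\sum_{V\le x/a}\frac{\Phi(V^s\bF(x))}{V}\le\frac{Ca}{x}\,\Phi\big(a^{-s}x^s\bF(x)\big)\sum_{V\le x/a}\Big(\frac{aV}{x}\Big)^{s\theta-1},
\]
and the last sum is bounded.
\end{proof}

With $a=1$ this proves the sufficiency statements in Theorems \ref{boxes} and \ref{simplices}.

\subsection{Proof of Theorem \ref{boxes}}

For necessity we build a packing from many scales. At each scale we use as many shapes as we can without causing too many intersections.

\begin{lemma}\label{lower}
There is $\eps=\eps(d)>0$ with the following property. Let $a>0$, let $I$ be a finite nonempty set of positive integers, and let $(q_k)_{k\in I}$ be nonincreasing with $q_k\le\bF(a2^k)$. Put $\rho_k=4^kq_k$ and $S=\sum_{k\in I}\Psi(\rho_k)$. Suppose that $\rho_k\ge16^{-k}$ for all $k\in I$, and that $S\le\eps$. Then
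\[
\EE w_n\ge caSn^d\qquad\text{for all }n\ge4^{1+(\max I)/d}.
\]
\end{lemma}

\begin{proof}
Put $r_k=\frac1{4d}\log_2(1/\rho_k)$. Then $r_k\le k/d$. Since $\rho_k\le\eps$, we also have $r_k\ge2d$ if $\eps$ is small.

A \emph{shape of level} $k\in I$ is a vector $b\in\ZZ^d$ with $\sum b_i=k$ and $|b_i-k/d|\le r_k$ for all $i$. The number of these is comparable to $r_k^{d-1}$, and hence to $\Psi(\rho_k)/\rho_k$. A box has shape $b$ if its side lengths satisfy $2^{b_i}\le\ell_i<2^{b_i+1}$. Since $0\le b_i\le2k/d$, there are $2^k$ such vectors of side lengths, and $Q_n$ contains at least $2^k(n/2)^d$ boxes of shape $b$.

Declare the boxes of level $k$ in $Q_n$ to be \emph{active} independently with probability $q_k$. Using extra randomness, we can do this so that every active box has weight greater than $a2^k$. Keep an active box if it meets no other active box of the same or a higher level. The kept boxes form a packing.

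Fix a box of shape $b$ and level $k$. The expected number of other active boxes of shape $b'$ and level $k'\ge k$ that meet it is at most
\begin{align*}
q_{k'}2^{k'}\prod_i\big(2^{b_i+1}+2^{b_i'+1}\big)&=2^d\rho_{k'}\prod_i\big(1+2^{b_i-b_i'}\big)\\
&\le C\rho_{k'}\big(1+(\rho_k\rho_{k'})^{-1/4}2^{k-k'}\big).
\end{align*}
Here we used $b_i-b_i'\le r_k+r_{k'}-(k'-k)/d$. Now $\Psi(\rho)\rho^{-1/4}\le C\rho^{1/3}$ for $\rho\le1$, and $\rho_{k'}\le4^{k'-k}\rho_k$. So the sum over all $b'$ and $k'\ge k$ is at most
\[
CS+C\rho_k^{-1/4}\sum_{k'\ge k}\rho_k^{1/3}\,2^{-(k'-k)/3}\le C\eps+C\eps^{1/12}.
\]
This is at most $1/2$ for small $\eps$. Each box of level $k$ is therefore kept with probability at least $q_k/2$, and
\[
\EE w_n\ge c\sum_{k\in I}\frac{\Psi(\rho_k)}{\rho_k}\cdot2^kn^d\cdot q_k\cdot a2^k=caSn^d.\qedhere
\]
\end{proof}

Suppose that \eqref{test} fails, and fix $a\ge1$. By \eqref{Phi} and the monotonicity of $\bF$, the series $\sum_k\Psi(4^k\bF(a2^k))$ diverges. Choose $\eta>0$ such that $\Psi\le\eps/2$ on $[0,\eta]$, and put
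\[
q_k=\min\big(\bF(a2^k),\,\eta4^{-k}\big),\qquad\rho_k=4^kq_k.
\]
The series $\sum_k\Psi(\rho_k)$ still diverges, and the terms with $\rho_k<16^{-k}$ have a finite sum. So there is a set $I$ as in Lemma \ref{lower} with $\eps/2\le S\le\eps$. This gives $\mu\ge ca$. Since $a$ was arbitrary, $\mu=\infty$.\qed

\subsection{Proof of Theorem \ref{simplices}}

It remains to show that $J_{1/d}=\infty$ implies $\mu=\infty$. We use thin simplices, which obstruct few cubes of smaller scales.

Fix affinely independent points $z_1,\dots,z_d\in(0,1)^{d-1}\times\{1/2\}$ with barycentre $z_0$, and a small constant $c_0$. Let $i_0$ be a large constant, let $i_0\le i\le j$, and put $\ell=2^j$. An \emph{$(i,j)$-plate} in $Q_\ell$ is a lattice simplex with vertices $p_0,\dots,p_d$ such that:
\begin{itemize}
\item $|p_l-\ell z_l|\le c_0\ell$ for $1\le l\le d$;
\item the first $d-1$ coordinates of $p_0$ are within $c_0\ell$ of those of $\ell z_0$;
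\item $p_0$ lies above the hyperplane through $p_1,\dots,p_d$, at a vertical distance in $(0,2^{j-i}]$.
\end{itemize}
If $c_0$ is small and $i_0$ is large, every plate is contained in $Q_\ell$, has diameter at least $c\ell$, and lies within distance $2^{-i}\ell$ of a hyperplane. The number of $(i,j)$-plates is at least $c\,\ell^{d^2}\ell^{d-1}2^{j-i}=c\,2^{d(d+1)j-i}$. We define plates in other dyadic cubes of side $\ell$ by translation.

Fix $a\ge1$ and put $\rho_k=2^{(d+1)k}\bF(a2^k)$, so that $\sum_k\rho_k^{1/d}=\infty$. Call an $(i,j)$-plate \emph{good} if its weight exceeds $a2^{dj-i}$. Call the pair $(i,j)$ \emph{admissible} if $i_0\le i\le j$ and $\rho_{dj-i}\ge2^{-di}$. The last condition says that
\[
2^{d(d+1)j-i}\,\bF(a2^{dj-i})\ge1.
\]
So for an admissible pair, each dyadic cube of side $2^j$ contains a good $(i,j)$-plate with probability at least $c$.

Let $u_j$ be the largest value of $2^{-i}$ over admissible pairs $(i,j)$, with $u_j=0$ if there is none. We claim that $\sum_ju_j=\infty$. The terms with $\rho_k<2^{-k}$ contribute a finite amount to $\sum_k\rho_k^{1/d}$. For any other $k$, take the least $i\ge i_0$ such that $d$ divides $k+i$ and $2^{-i}\le\rho_k^{1/d}$. Put $j=(k+i)/d$. Then
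\[
2^{-i}\ge2^{-d}\min\big(2^{-i_0},\rho_k^{1/d}\big).
\]
In particular $i\le k/d+C$, so $i\le j$ for large $k$, and the pair $(i,j)$ is admissible. Different values of $k$ give different pairs. Thus the sum of $2^{-i}$ over admissible pairs diverges. That sum is at most $2\sum_ju_j$, which proves the claim.

Let $\eps$ be a small constant and $j_0$ a large one, and assume that $2^{-i_0}\le\eps/2$. By the claim, there is a finite set $I$ of indices with $u_j>0$, all congruent modulo $j_0$, such that
\[
\eps/2\le\sum_{j\in I}u_j\le\eps.
\]
Put $n=2^{\max I}$. For each $j\in I$, let $i$ be given by $2^{-i}=u_j$. In each open dyadic cube of side $2^j$ in $Q_n$, select one good $(i,j)$-plate if there is one. Keep it if its cube meets no plate selected at a higher level. The kept plates form a packing.

A plate selected at level $j'>j$ meets at most a fraction $C(u_{j'}+2^{j-j'})$ of the level $j$ cubes inside its own cube. So the fraction of level $j$ cubes that are obstructed is always at most $C\eps+C2^{-j_0}\le1/2$. For large $j_0$, plates of different levels have different diameters, so the selections at different levels are independent. Therefore
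\[
\EE w_n\ge c\sum_{j\in I}\Big(\frac n{2^j}\Big)^d a\,2^{dj}u_j\ge can^d.
\]
None of the constants depends on $a$, and so $\mu=\infty$.\qed

\section{Proofs for heavier tails}

In this section constants may also depend on $\bF$.

\subsection{Proof of Theorem \ref{critical}}

Put $a_n=(\log n)^{1/2}(\log\log n)^{(d-1)/2}$. For each fixed $A\ge1$ and all large $n$, the quantity $\Psi((Aa_n)^{-2})\log n$ is comparable to $A^{-2}$, with constants that do not depend on $A$.

For the lower bound, apply Lemma \ref{lower} with $a=Aa_n$ and $q_k=\bF(a2^k)$. Let $I$ be the set of integers in $[\frac d8\log_2n,\frac d4\log_2n]$. Then $\rho_k\asymp a^{-2}$ and $S\asymp A^{-2}$. So the hypotheses hold if $A$ is a large constant and $n$ is large, and we obtain $\EE w_n\ge cn^da_n$.

For the upper bound, let $\widetilde w_n$ be the optimum for the truncated weights $\widetilde v_T=\min(v_T,n^d)$. Then
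\begin{equation}\label{trunc}
\EE|w_n-\widetilde w_n|\le K_n\,\EE(v-n^d)_+\le Cn^d.
\end{equation}
Proposition \ref{upper} with $a=a_n$ gives
\[
\EE\widetilde w_n\le a_nn^d\big(1+C\Psi(a_n^{-2})\log n\big)\le Cn^da_n.
\]

For the fluctuations, let $\pi$ be an optimal packing for the truncated weights. Resampling one weight lowers $\widetilde w_n$ by at most $\widetilde v_T$, and only if $T\in\pi$. By \eqref{es} and \eqref{levels},
\[
\operatorname{Var}\widetilde w_n\le\EE\sum_{T\in\pi}\widetilde v_T^{\,2}\le\int_0^{n^d}2x\,\EE N(x)\,dx\le Cn^{2d}.
\]
Combining this with \eqref{trunc} completes the proof.\qed

\subsection{Proof of Theorem \ref{heavy}}

We approximate by the heaviest tiles, following \cite{HM,FMS}. For $\eps>0$, let $w^\eps$ be the optimum over the tiles $Y_i$ with $M_i>\eps$. Let $w_n^\eps$ be the optimum over the lattice tiles with $v_T>\eps b_n$.

The number of $i$ with $M_i>x$ is Poisson with mean $x^{-\alpha}$. In particular $w^\eps$ is finite. By \eqref{psi},
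\begin{equation}\label{tail1}
\EE(w-w^\eps)\le\int_0^\eps\psi(x^{-\alpha})\,dx\le C\eps^{1-\alpha/s},
\end{equation}
so $w<\infty$ a.s. In the lattice model, \eqref{levels} gives
\[
\EE(w_n-w_n^\eps)\le\int_0^{\eps b_n}\EE N(x)\,dx\le Cn^d\int_0^{\eps b_n}\bF(x)^{1/s}\,dx.
\]
By Karamata's theorem, the last integral is asymptotic to $(1-\alpha/s)^{-1}\eps b_n\bF(\eps b_n)^{1/s}$. Also $K_n\bF(\eps b_n)\to\eps^{-\alpha}$ and $K_n\asymp n^{ds}$. Hence
\begin{equation}\label{tail2}
\limsup_{n\to\infty}\,b_n^{-1}\EE(w_n-w_n^\eps)\le C\eps^{1-\alpha/s}.
\end{equation}

Order the lattice tiles by decreasing weight, breaking ties at random. For fixed $k$, the first $k$ weights divided by $b_n$ converge in distribution to $(M_1,\dots,M_k)$, by the standard limit theorem for extreme order statistics. The corresponding tiles form a uniform sample without replacement, independent of the ordered weights. After scaling by $1/n$ they converge in distribution to $(Y_1,\dots,Y_k)$.

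Almost surely no $M_i$ equals $\eps$, only finitely many exceed it, and any two of the $Y_i$ either intersect or have disjoint closures. So the optimum over weights above $\eps$ is a.s.\ continuous at the limit, and $w_n^\eps/b_n\to w^\eps$ in distribution. Letting $\eps\to0$ and using \eqref{tail1} and \eqref{tail2} proves the theorem.\qed

\end{document}
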